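\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.4cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cM}{\mathcal M}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\Imm}{Im}

\title{Real-analytic Jordan curves in $\R^3$ that bound\\ embedded minimal surfaces of unbounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

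\begin{abstract}
We prove that some real-analytic Jordan curve in $\R^3$ bounds a compact embedded orientable minimal surface of every
positive even genus. We also prove that the curve $\theta\mapsto((3+\cos\theta)e^{4i\theta},\sin\theta)$ bounds embedded
nonorientable minimal surfaces with any positive even number of cross-caps. So when the topological type is left free, the
finiteness question for Plateau's problem has a negative answer, even for analytic Jordan curves and embedded surfaces.

The surfaces are obtained from two sheets joined by a prescribed number of bridges inside a mean-convex solid torus. The
wire holds the sheets apart, so the number of bridges is arbitrary. For each number we study the balancing problem in a long
straight tube, whose length depends on that number, and find that all solutions are nondegenerate and have the same index. A
degree argument then carries one solution of each type to a single fixed curve.
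\end{abstract}

\medskip\noindent{\small\textit{2020 Mathematics Subject Classification.} 53A10; 49Q05, 58E12.}

\section{Introduction}

\paragraph{The objects.} A curve \emph{bounds} a minimal surface $M$ if $M$ is compact, smooth up to its boundary, and has
that curve as its boundary. One of the oldest questions about Plateau's problem is whether a sufficiently regular Jordan
curve in $\R^3$ can bound infinitely many minimal surfaces; see~\cite{Nitsche} for its history. The question can be asked for
one topological type or for all types together. We treat the second form, with the strongest regularity for the curve, real
analyticity, and the strongest regularity for the surfaces, embeddedness.

\paragraph{Finiteness and its known failures.} A real-analytic Jordan curve bounds finitely many least-area
disks~\cite{Tomi}. A smooth curve bounds finitely many oriented area-minimizing surfaces, all genera
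included~\cite{HardtSimon}. A generic curve bounds finitely many minimal disks~\cite{BohmeTromba}. If the total curvature of
the curve is less than $4\pi$, its minimal surfaces are embedded~\cite{EWW} and their genus is bounded in terms of the
curve~\cite{Tinaglia}. Infinite families are known when one of our hypotheses is dropped.
\begin{itemize}[nosep]
\item Curves with a singular point: Courant~\cite{Courant}; see also Fleming's example of infinite genus~\cite{Fleming}.
\item Several boundary curves: four coaxial circles bound continua of minimal surfaces of arbitrarily large
genus~\cite{Morgan81}, and three circles suffice for a continuum~\cite{GH}.
\item Other ambient spaces: an analytic Jordan curve in $\R^4$ can bound a continuum of least-area
surfaces~\cite{Morgan76}. Recently Bernstein and Ketover~\cite{BK} proved that a great circle in $\mathbb S^3$ bounds
embedded nonorientable minimal surfaces of unbounded genus. They describe it as the first known analytic Jordan curve with
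infinitely many embedded minimal surfaces of distinct types.
\end{itemize}
The boundaries in the last two items have continuous symmetry groups. In $\R^3$ the only such Jordan curve is the circle,
and it bounds only a flat disk. Kapouleas has announced a general desingularization theorem~\cite{Kapouleas}, from which one
would expect infinite families near suitable self-intersecting surfaces. We know of no published proof in that generality,
and we do not use it.

\paragraph{Main result.} To our knowledge the following are the first examples of analytic Jordan curves in $\R^3$ that
bound infinitely many minimal surfaces.

\begin{introthm}\label{A}
There is a real-analytic Jordan curve in $\R^3$ that bounds an embedded orientable minimal surface of genus $\gamma$ for
every even $\gamma\geq2$.
\end{introthm}

\begin{introthm}\label{B}
Let $R>2$. For every even $n\geq2$ the Jordan curve
\[
 \Gamma_R(\theta)=\bigl((R+\cos\theta)\cos4\theta,\ (R+\cos\theta)\sin4\theta,\ \sin\theta\bigr)
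\]
bounds an embedded nonorientable minimal surface with $n$ cross-caps.
\end{introthm}

\paragraph{The construction.} Both theorems come from one statement about a solid torus $N$, a curve
$\Gamma\subset\partial N$ that runs four times along $N$, and an involution $\iota$. These are defined in
Section~\ref{sec:def}, together with a class of flat mean-convex metrics that we call \emph{joined to the model}.

\begin{introthm}\label{C}
Let $g$ be a metric on $N$ that is joined to the model. For every odd $k\geq1$ the curve $\Gamma$ bounds an embedded
$\iota$-invariant $g$-minimal surface of Euler characteristic $-k$.
\end{introthm}

Theorem~\ref{B} is the case of a torus of revolution. For Theorem~\ref{A} we lift the surfaces to a double cover and
join the two boundary components by Schwarz reflection in a segment.

\paragraph{Why the wire helps.} A similar principle appears in Kozyrev's work on exterior free-boundary
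surfaces~\cite{Kozyrev}: once something other than the bridges keeps two sheets apart, the number of bridges can be
prescribed. In that paper the growth of the ends does this. What remains is to balance a row of bridges along a circle,
where equal spacing is nondegenerate up to a rotation that a reflection removes. Each type is obtained in a degenerate regime
depending on the type, and Section~10 of~\cite{Kozyrev} suggests degree theory as a way of leaving that regime.

Here four strands of the wire hold the sheets apart. In a straight tube they sit at the corners of a square and can be
spanned by two horizontal or by two vertical strips. A surface passes from one choice to the other through a saddle, and two
consecutive saddles make a bridge. The square is the critical cross-section, at which a single saddle can slide freely. We
control $k$ saddles only when the tube is long in terms of $k$. For the finiteness question this dependence on the type is
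the main obstacle, since one curve must serve for all $k$, and the degree removes it. No estimate from~\cite{Kozyrev} is
used, and our bridges are not small.

The degree is that of White~\cite{White87a,White89}, used with a symmetry as by Hoffman and White~\cite{HW}. In a
mean-convex ball their count is even for every connected surface other than the disk. In a solid torus the degree turns out
to be nonzero for infinitely many types.

\paragraph{Structure of the proof.}
\begin{enumerate}[nosep]
\item In the straight tube every solution has two mirror planes, and a quarter of it is a strip (Section~\ref{sec:model}).
\item Its Gauss map is given by an alternating sum of Green functions (Section~\ref{sec:green}).
\item In a long tube the matching equations force the saddles apart (Section~\ref{sec:finite}).
\item Then every solution is nondegenerate, with index $(k-1)/2$ (Section~\ref{sec:linear}).
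\item Compactness for fixed $k$ makes the signed count invariant (Section~\ref{sec:nonlinear}).
\item The three theorems are deduced in Section~\ref{sec:proof}.
\end{enumerate}

\paragraph{What is not claimed.} We do not address whether an analytic Jordan curve in $\R^3$ can bound infinitely many
minimal surfaces of one type, for instance disks. Our curves have a symmetry of order two or four, and they do not lie on
the boundary of their convex hull. No estimate is uniform in the genus, and we do not determine the limit of the surfaces.

\section{Definitions and conventions}\label{sec:def}

Let $D$ be the closed unit disk in $\mathbb C$. On $\R\times D$ put
\[
 T(s,\zeta)=(s+1,i\zeta),\qquad \iota(s,\zeta)=(-s,\bar\zeta),\qquad N=(\R\times D)/\langle T\rangle .
\]
The four lines $\{\zeta^4=-1\}$ are permuted cyclically by $T$. They project to a Jordan curve $\Gamma\subset\partial N$,
which represents four times a generator of $H_1(N;\Z)$. The map $\iota$ descends to $N$ and preserves $\Gamma$. Its fixed
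set consists of a diameter of $\{s=0\}$, which misses $\Gamma$, and a diameter of $\{s=\frac12\}$, whose ends lie on $\Gamma$.

A function is \emph{$2$-convex} if its Hessian has positive trace on every tangent $2$-plane. Such a function is strictly
subharmonic on every minimal surface.

\begin{definition}
A pair $(g,\psi)$ is \emph{admissible} if $g$ is a flat $\iota$-invariant metric on $N$, and $\psi$ is $2$-convex, negative
in the interior, and zero with $d\psi\neq0$ on $\partial N$. The \emph{model pairs} are
\[
 g_\Lambda=\Lambda^2ds^2+|d\zeta|^2,\qquad \psi=|\zeta|^2-1\qquad(\Lambda>0).
\]
A metric is \emph{joined to the model} if it belongs to a pair that can be connected to a model pair by a smooth path of
admissible pairs.
\end{definition}

Fix an odd integer $k\geq1$. Let $\cM_k(g)$ be the set of compact embedded $\iota$-invariant $g$-minimal surfaces
$M\subset N$ with $\partial M=\Gamma$ and $\chi(M)=-k$. By the maximum principle for $\psi$, such an $M$ meets $\partial N$
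only in $\Gamma$ and has no closed component. Hence it is connected. It is nonorientable because $[\Gamma]\neq0$, so it has
$k+1$ cross-caps. The words \emph{index} and \emph{nondegenerate} refer to the second variation of area on $\iota$-invariant
normal fields that vanish on $\Gamma$.

\paragraph{Quoted results.} Flat metrics are locally Euclidean, so we state these for $\R^3$.
\begin{enumerate}[nosep,label=(Q\arabic*)]
\item Let $M_j$ be properly embedded minimal surfaces in an open set, with locally bounded area and $\int|A|^2$, whose
boundaries converge smoothly to an embedded curve. Then a subsequence converges smoothly, with multiplicity and up to the
boundary, away from a discrete set. Off the boundary curve the limit is a smooth embedded minimal surface, and the
convergence is smooth along each component of multiplicity one~\cite{White87b,White18}.
\item If the limit has density $\frac12$ at a point of the boundary curve, the convergence is smooth with multiplicity one
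near that point. Likewise a stationary surface with smooth boundary is smooth near a boundary point of density
$\frac12$~\cite{Allard}.
\item A compact minimal surface bounded by a smooth Jordan curve of total curvature less than $3\pi$ is a
disk~\cite{White22}.
\end{enumerate}

\section{The straight tube and its minimal surfaces}\label{sec:model}

In Sections~\ref{sec:model}--\ref{sec:linear} the metric is $g_\Lambda$. We use the Euclidean coordinates $x=\Lambda s$ and
$y+iz=\zeta$, and put $a=2^{-1/2}$. Then $\Gamma$ lifts to the four lines $|y|=|z|=a$, and
\[
 T(x,y,z)=(x+\Lambda,-z,y),\qquad \iota(x,y,z)=(-x,y,-z).
\]

\begin{lemma}\label{lem:exist}
The set $\cM_k(g_\Lambda)$ is not empty.
\end{lemma}

\begin{proof}
The example is a part of Schwarz's CLP surface. Put $d=\Lambda/k$. Let $P$ be the minimal graph over
$[-\frac d2,\frac d2]\times[-a,a]$ with boundary values $z=|y|$. It is even in $x$ and in $y$, it is bounded by a hexagon
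with right angles, and its interior lies in the open prism $\{|x|<\frac d2,\ |y|<z<a\}$. For each $j\in\Z$ translate $P$ by
$jd$ along the $x$-axis, and take the two copies rotated about this axis by $j\pi/2$ and $j\pi/2+\pi$.

The prisms of these copies are disjoint. Each slanted edge belongs to two copies, which are exchanged by the half-turn about
that edge. By the reflection principle the union is a smooth minimal surface, except possibly for branch points at the
vertices. At a vertex on one of the four lines we also reflect in that line. The surface is embedded near each vertex, so
there are no branch points. It is invariant under $\iota$, and under $T$ because $k$ is odd. Its quotient has $2k$ faces,
$8k$ edges and $5k$ vertices, so $\chi=-k$.
\end{proof}

Now let $M\in\cM_k(g_\Lambda)$ be arbitrary. Let $\widetilde M\subset\R^3$ be its lift, and let $\widehat M$ be the compact
quotient of $\widetilde M$ by the translation $T^4$.

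\begin{lemma}[Mirrors]\label{lem:mirrors}
The surface $\widetilde M$ is symmetric in the planes $y=0$ and $z=0$. It has a unit normal $\nu$ with $\nu_y<0$ on
$\{y>0\}$ and $\nu_z>0$ on $\{z>0\}$. This normal is preserved by $\iota$ and by the two reflections, and reversed by $T$.
\end{lemma}

\begin{proof}
The functions $y$ and $z$ are harmonic on $\widehat M$, so $\widehat M$ lies in the square tube $\{|y|,|z|\leq a\}$. No
component lies in a face of the tube: it would be the whole face, and its image under $T$ would share a boundary line with
it. So the interior of $\widehat M$ lies in the open tube. By the Hopf lemma $\nu_y$ and $\nu_z$ do not vanish on the four
lines.

Together with the faces $y=\pm a$, the surface $\widehat M$ bounds a region $W$. The rest $W'$ of the tube is adjacent to
the faces $z=\pm a$. Let $\nu$ point out of $W$. The map $T$ exchanges $W$ and $W'$, and $\iota$ preserves them.

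We apply Alexandrov reflection to $W$ with the planes $z=\lambda$, as in~\cite{Schoen}. For $\lambda$ near $a$, the
reflection of $W\cap\{z>\lambda\}$ lies in $W$ and $\nu_z>0$ on $\{z\geq\lambda\}$. For $0<\lambda<a$ the reflected upper
lines lie in the open faces $y=\pm a$, which $\widehat M$ avoids, and the reflected surface stays above the lower lines. So a
first failure at some $\lambda>0$ would be an interior contact, or a point of $\{z=\lambda\}$ with $\nu_z=0$. In both cases
a component of $\widehat M$ would be symmetric in $\{z=\lambda\}$. This is impossible, as its boundary is nonempty and lies
at the heights $\pm a$. Thus we reach $\lambda=0$. The same argument from below gives the symmetry. For $y$, use $W'$ in
place of $W$.
\end{proof}

Put $Q=\widetilde M\cap\{y\geq0,z\geq0\}$. Its boundary consists of the line $y=z=a$ and a \emph{free boundary} in the
mirror planes. The Gauss map sends $Q$ into the lune $\{\nu_y\leq0\leq\nu_z\}$, which has angle $\pi/2$ and vertices
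$\pm e_x$. We call the points of $\widetilde M$ on the $x$-axis \emph{saddles}, and denote their abscissas by
$\dots<s_j<s_{j+1}<\cdots$.

\begin{lemma}[The strip]\label{lem:strip}
\leavevmode
\begin{enumerate}[nosep]
\item The saddles are exactly the points where $\nu=\pm e_x$. The Gauss map is unbranched there, the signs alternate, and
$s_{j+k}=s_j+\Lambda$.
\item There is a conformal coordinate $w=x+it$ that maps $Q$ onto a strip $\R\times[0,F]$, with the free boundary at
$t=0$. Here $F\leq2a$.
\item If $\omega=\artanh\nu_x$, the metric of $Q$ is $\cosh^2\omega\,|dw|^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:mirrors}, $\nu_y=\nu_z=0$ exactly where $y=z=0$. At such a point $Q$ has a right angle. If the Gauss map
were branched there, the image of this angle would not fit in the lune. The axis crosses $\widetilde M$ transversally,
entering and leaving $W$ in turn, so the signs alternate. The field $\nabla x$ descends to $M$ and is nonzero and tangent
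along $\Gamma$. Its zeros are the saddles, each of index $-1$. As $\chi(M)=-k$, there are $k$ of them in a period.

Away from the saddles, a slice $Q\cap\{x=\text{const}\}$ is tangent to $(0,\nu_z,-\nu_y)$. So $y$ and $z$ are nondecreasing
along it, $y+z$ is increasing, and it can end only on the line $y=z=a$. Just one arc ends at each point of this line. Hence
each slice is a single arc from the free boundary to the line, of length at most $2a$, and $Q$ is a strip.

The conormal derivative of $x$ vanishes on $\partial Q$, so the harmonic conjugate $t$ of $x$ is constant on both boundary
curves. It is strictly monotone on slices, which gives the coordinate $w$. Finally $|\nabla x|^2=1-\nu_x^2=\sech^2\omega$.
This proves (3), and shows that $F$ is at most the length of a slice.
\end{proof}

\section{Green functions and pole fields}\label{sec:green}

The Green function of the strip, with a pole at $0$, Neumann condition at $t=0$ and Dirichlet condition at $t=F$, is
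\[
 G(w)=-\tfrac12\log\Bigl|\tanh\frac{\pi w}{4F}\Bigr|=\tfrac12\artanh\frac{\cos(\pi t/2F)}{\cosh(\pi x/2F)} .
\]
For $0\leq t<F$ it is positive and even in $x$, and it decreases exponentially in $|x|$. Moreover
\begin{equation}\label{eq:G}
 G(x+it)\leq\frac{G(it)}{\cosh(\pi x/2F)},\qquad\qquad \int_0^\infty\sinh G(x)\,dx=F .
\end{equation}
The inequality follows from the convexity of $\artanh$ on $[0,1)$. The substitution $u=\tanh(\pi x/4F)$ turns the integral
into $\frac{2F}\pi\int_0^1u^{-1/2}(1+u)^{-1}du$.

\begin{lemma}\label{lem:poles}
Number the saddles so that $\nu_x=(-1)^j$ at $s_j$. Then
\begin{equation}\label{eq:omega}
 \omega(w)=\sum_{j\in\Z}(-1)^jG(w-s_j).
\end{equation}
The free arc over $(s_j,s_{j+1})$ lies in one mirror plane. It satisfies $dz/dx=-\sinh\omega$ if this plane is $y=0$, and
$dy/dx=\sinh\omega$ if it is $z=0$. In particular the \emph{matching equations}
\begin{equation}\label{eq:match}
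 \int_{s_j}^{s_{j+1}}\sinh\omega(x)\,dx=0\qquad(j\in\Z)
\end{equation}
hold.
\end{lemma}

\begin{proof}
The function $\omega$ is the logarithm of the modulus of the stereographic Gauss map, so it is harmonic away from the
saddles. It vanishes at $t=F$, and by symmetry it satisfies the Neumann condition on the free arcs. At a saddle
$\sqrt{w-s_j}$ is a local coordinate and the Gauss map is unbranched, so
$\omega=-\frac12(-1)^j\log|w-s_j|+O(1)$. The difference of the two sides of~\eqref{eq:omega} is therefore bounded, periodic
and harmonic, with homogeneous boundary conditions. Hence it is zero.

On a free arc $\nu$ equals $(\tanh\omega,0,\sech\omega)$ or $(\tanh\omega,-\sech\omega,0)$, which gives the slopes. Both
ends of the arc lie on the axis, which gives~\eqref{eq:match}.
\end{proof}

\section{The finite matching problem}\label{sec:finite}

We do not need to solve~\eqref{eq:match}. It is enough to know that the saddles cannot form clusters. We use repeatedly that
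an alternating sum with decreasing terms lies between $0$ and its first term.

\begin{proposition}\label{prop:gaps}
There is $\Lambda_k$ such that, for $\Lambda\geq\Lambda_k$, every $M\in\cM_k(g_\Lambda)$ satisfies $s_{j+1}-s_j\geq F$ for
all $j$.
\end{proposition}

\begin{proof}
Suppose this fails along a sequence $\Lambda\to\infty$. Rescale each surface so that $F=1$, and keep the letter $a$ for the
rescaled half-width. By Lemma~\ref{lem:strip}(2) the rescaled period still tends to infinity. Pass to a subsequence along
which each of the $k$ gaps in a period is bounded or tends to infinity. Both kinds occur. After renumbering, there are fixed
$m\geq2$ and $C>0$ with
\[
 s_m-s_1\leq C,\qquad s_1-s_0\to\infty,\qquad s_{m+1}-s_m\to\infty .
\]
The overall sign of $\omega$ plays no role, so we take $\omega=\sum(-1)^{j-1}G(\cdot-s_j)$.

\emph{Odd $m$.} On $(s_1,s_2)$ the terms with $3\leq j\leq m$ add up to at least $G(s_m-x)\geq G(C)$. The terms with
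$j\leq0$ or $j>m$ contribute $o(1)$. So eventually
\[
 \omega(x)>G(x-s_1)-G(s_2-x)\qquad\text{on }(s_1,s_2).
\]
The right side is odd about the midpoint of the interval. Hence $\int_{s_1}^{s_2}\sinh\omega>0$, contrary
to~\eqref{eq:match}.

\emph{Even $m$.} Let $x_0$ be the midpoint of $(s_0,s_1)$. We may assume that this free arc lies in $y=0$, since the other
case is the same with $y$ and $z$ exchanged. On the segment $x=x_0$ of the strip, $\omega$ and its gradient tend to zero
uniformly. The Gauss map is conformal, so it stretches lengths in the $w$-plane by $\sech\omega\,|\nabla\omega|$. Thus
$\nu=e_z+o(1)$ along the whole slice. The slice therefore has length $1+o(1)$ and direction $e_y+o(1)$. It joins a point
$(x_0,0,z_0)$ to $(x_0,a,a)$, so $a=1+o(1)$ and $z_0=1+o(1)$.

On the other hand, $z_0=|\int_{x_0}^{s_1}\sinh\omega|$ by Lemma~\ref{lem:poles}. For $x\in(x_0,s_1)$ put $u=s_1-x$. Since
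$m$ is even, the terms with $1\leq j\leq m$ add up to a number between $0$ and
\[
 G(u)-G(s_m-x)\leq G(u)-G(u+C).
\]
The remaining terms are bounded by $e(x)=G(x-s_0)+G(s_{m+1}-x)$, whose supremum and integral on $(x_0,s_1)$ tend to zero.
For $b\geq0$ we have $\sinh(b+e)\leq\exp(e)\sinh b+\sinh e$. With~\eqref{eq:G} this gives
\[
 \limsup z_0\leq\int_0^\infty\sinh\bigl(G(u)-G(u+C)\bigr)\,du<1,
\]
a contradiction.
\end{proof}

\section{The linear problem}\label{sec:linear}

Let $\Lambda\geq\Lambda_k$ and $M\in\cM_k(g_\Lambda)$. We compute the index by cutting $Q$ into pieces with a known Gauss
image, a method of Montiel and Ros~\cite{MR}.

\begin{lemma}[Nodal domains]\label{lem:nodal}
Each component of $\{\nu_x\neq0\}$ in the interior of $Q$ has exactly one saddle in its closure, and each saddle $s_j$
belongs to exactly one such component $\Omega_j$. The Gauss map takes $\Omega_j$ conformally and bijectively onto an open
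octant of the sphere.
\end{lemma}

\begin{proof}
By~\eqref{eq:omega}, \eqref{eq:G} and Proposition~\ref{prop:gaps}, for $0<t<F$,
\[
 (-1)^j\omega(s_j+it)\geq G(it)-2G(F+it)\geq\Bigl(1-\frac2{\cosh(\pi/2)}\Bigr)G(it)>0 .
\]
So a component of sign $(-1)^j$ is trapped between two consecutive vertical segments of the opposite sign. It is bounded,
and it has at most one saddle in its closure. By the maximum principle for $\omega$ it has at least one. Near a saddle
$\omega$ has a fixed sign, so only one component reaches that saddle.

The Gauss map sends $\Omega_j$ into an open half of the lune, which is an octant, and sends $\partial\Omega_j$ into the
boundary of that octant. It is thus a branched covering. The vertex $\pm e_x$ is attained only at $s_j$, where the map is
unbranched, so the degree is one.
\end{proof}

\begin{proposition}\label{prop:index}
For $\Lambda\geq\Lambda_k$, every $M\in\cM_k(g_\Lambda)$ is nondegenerate and has index $(k-1)/2$.
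\end{proposition}

\begin{proof}
Invariant normal fields on $M$ are the fields $u\nu$ on $\widehat M$ with $u\circ T=-u$ and $u\circ\iota=u$. Their second
variation is a positive multiple of
\[
 B(u)=\int_{\widehat M}|\nabla u|^2-|A|^2u^2 .
\]

\emph{Odd parts.} Decompose $u$ according to its parities in $y$ and $z$. The four parts are $B$-orthogonal. The part that
is even in both variables is again invariant, because $T$ and $\iota$ normalize the group generated by the two reflections.

On functions odd in $z$ the form $B$ is positive definite. Indeed, $\nu_z$ is a positive Jacobi field on
$\widehat M\cap\{z>0\}$. It does not vanish on the boundary lines, and every component of this set reaches one of them. So
the first Dirichlet eigenvalue of that set is positive. The same holds for functions odd in $y$. Hence only functions even
in both variables contribute to the index and the kernel. These are the functions on $Q$ that vanish at $t=F$ and satisfy
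\begin{equation}\label{eq:sym}
 u(w+\Lambda)=-u(w),\qquad u(-\bar w)=u(w).
\end{equation}

\emph{Even parts.} Let $\mathcal V$ be the space of functions satisfying~\eqref{eq:sym} that equal a constant multiple
$c_j|\nu_x|$ on each $\Omega_j$. Let $\mathcal P$ be the space of those with $\int_{\Omega_j}|A|^2u=0$ for all $j$. The whole
space is $\mathcal V\oplus\mathcal P$.

Under the Gauss map, the part of $B$ on $\Omega_j$ becomes $\int|\nabla u|^2-2u^2$ on an octant. It vanishes for
$u=\nu_x$. The Neumann eigenfunctions of the octant are the spherical harmonics that are even in all three variables, so
its lowest Neumann eigenvalues are $0$ and $6$. Therefore $B=0$ on $\mathcal V$, and $B$ is positive definite on
$\mathcal P$. By the min-max principle there are exactly $\dim\mathcal V$ nonpositive eigenvalues.

Suppose that $u=v+p$, with $v\in\mathcal V$ and $p\in\mathcal P$, is a Jacobi field. Then $B(p)=B(u-v)=B(v)=0$, so $p=0$.
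By unique continuation $u$ is a constant multiple of $\nu_x$. The reflection $x\mapsto-x$ is the product of $\iota$ and a
mirror, so it preserves $\widetilde M$ and $W$. Hence $\nu_x$ is odd in $x$, and~\eqref{eq:sym} gives $u=0$.

\emph{Counting.} As $\nu_x$ is odd, there is no saddle at $x=0$. The $k$ saddles in $\R/\Lambda\Z$ are symmetric under
$x\mapsto-x$, and $k$ is odd. So one saddle lies at $\Lambda/2$, and $(k-1)/2$ lie in $(0,\Lambda/2)$. By~\eqref{eq:sym} the
coefficient $c_j$ of the first vanishes, while those of the others are free and determine all the rest. Thus
$\dim\mathcal V=(k-1)/2$.
\end{proof}

\section{The nonlinear problem and the degree}\label{sec:nonlinear}

The arguments of this section follow White~\cite{White87a,White87b,White89}. We give the proofs because we need varying
metrics, a symmetry, nonorientable surfaces and, later, corners.

\subsection{Compactness}

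\begin{lemma}[Boundary cones]\label{lem:cone}
Let $M_j$ be embedded minimal surfaces near $q\in\R^3$, with bounded area and $\int|A|^2$, converging to a varifold $V$.
Suppose that their boundaries converge smoothly away from $q$, with bounded length, to an arc that is smooth at $q$ or has a
right-angled corner there. Suppose also that the tangent cone of $\operatorname{spt}V$ at $q$ lies in a convex cone that
contains no plane. Then every tangent cone of $V$ at $q$ is a half-plane, respectively a quarter-plane, with multiplicity
one.
\end{lemma}

\begin{proof}
Tangent cones exist by the boundary monotonicity formula. Each is a limit of dilations of the $M_j$ whose boundaries
converge to two rays, smoothly away from the vertex. By (Q1) these dilations converge smoothly near almost every sphere about
the vertex. The link therefore consists of one geodesic arc joining the two rays, and possibly some great circles. The cone
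over a great circle, or over an arc longer than $\pi$, has a plane as its convex hull. So only an arc of length $\pi$,
respectively $\pi/2$, remains.
\end{proof}

\begin{proposition}\label{prop:compact}
Let admissible pairs $(g_j,\psi_j)$ converge smoothly to an admissible pair $(g,\psi)$, and let $M_j\in\cM_k(g_j)$. Then a
subsequence converges smoothly, with multiplicity one, to a member of $\cM_k(g)$.
\end{proposition}

\begin{proof}
Integrating $\Delta\psi_j\geq c>0$ over $M_j$ bounds the areas. By the Gauss--Bonnet formula, $\int|A|^2$ is at most
$4\pi k$ plus twice the total curvature of $\Gamma$.

For a small fixed $\delta>0$ and every $\alpha$, the function $\psi_j+\delta\Ree(e^{i\alpha}(\zeta^4+1))$ is $2$-convex and
vanishes on $\Gamma$. Hence
\[
 M_j\subset\{\psi_j+\delta|\zeta^4+1|\leq0\}.
\]
The limit of these sets meets $\partial N$ only in $\Gamma$, and its tangent cones along $\Gamma$ are wedges of angle less
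than $\pi$. By Lemma~\ref{lem:cone} and (Q2), a subsequence converges smoothly with multiplicity one near $\Gamma$. By (Q1)
the limit is smooth and embedded elsewhere. It has no closed component, because $\psi$ is $2$-convex. So every component
reaches $\Gamma$ and has multiplicity one, and the convergence is smooth everywhere.
\end{proof}

\subsection{Continuation}

\begin{proposition}\label{prop:degree}
Let $(g_t,\psi_t)$, $0\leq t\leq1$, be a smooth path of admissible pairs. Suppose that $\cM_k(g_0)$ is nonempty and that its
members are nondegenerate with the same index. Then $\cM_k(g_1)$ is nonempty.
\end{proposition}

\begin{proof}
The set $\cM=\{(t,M):M\in\cM_k(g_t)\}$ is compact by Proposition~\ref{prop:compact}. Assume that it has no point with $t=1$.

\emph{Transversality.} Each $M$ is transverse to $\partial N$. So the nearby invariant surfaces with boundary $\Gamma$ are
graphs of invariant $C^{2,\alpha}$ normal fields that vanish on $\Gamma$. The mean curvature is a smooth Fredholm map of this
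field. Its derivative is $-J$, where $J$ is the self-adjoint operator of the second variation.

Let $f$ be an invariant function supported in the interior of $N$. To first order, multiplying the metric by $e^{2f}$
changes the mean curvature vector by $-2\nabla^\perp f$. Since $M$ is embedded, for each nonzero $e\in\ker J$ there is such
an $f$ with $\int_M\langle\nabla f,e\rangle\neq0$. Indeed, take $f_0+f_0\circ\iota$, where $\nabla^\perp f_0$ is $e$ times a
cutoff function. By compactness we can choose $f_1,\dots,f_m$ so that, for the metrics
\[
 g_{t,\sigma}=\exp\Bigl(2t\sum\sigma_if_i\Bigr)g_t ,
\]
the mean curvature is a submersion in the field and $\sigma$ at all points of $\cM$. At $t=0$ this holds by nondegeneracy.

The solutions $(t,\sigma,M)$ near $\cM$ then form a manifold of dimension $m+1$. Fix a relatively compact open
neighbourhood of $\cM$ in it, with closure disjoint from $\{t=1\}$. Its frontier avoids $\{\sigma=0\}$. By Sard's theorem,
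for some small $\sigma$ the level set of $\sigma$ in this neighbourhood is a compact $1$-manifold with boundary $\cM_k(g_0)$.
Along it the mean curvature is a submersion in the field and $t$. So it contains an arc that joins two members of
$\cM_k(g_0)$.

\emph{Signs.} Parametrize this arc regularly. Let $V$ be the normal velocity of the surface, and let $Y$ be the
$t$-derivative of the mean curvature vector of a fixed surface. Then $JV=t'Y$ and $(V,t')\neq0$. If $\ker J=0$, it follows
that $t'\neq0$. Otherwise the submersion property shows that $\ker J$ is a line not orthogonal to $Y$. Then $t'=0$, and $V$
spans $\ker J$. Put
\[
 \epsilon=(-1)^{\ind}\sign t'\quad\text{if }\ker J=0,\qquad
 \epsilon=(-1)^{\ind}\sign\langle Y,V\rangle_{L^2}\quad\text{otherwise}.
\]
We claim that $\epsilon$ is locally constant. This is clear where $\ker J=0$. Near a degenerate point of index $i_0$, let
$\lambda$ be the simple eigenvalue near zero and $e$ a continuous unit eigenfield. Then
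\[
 \lambda\langle V,e\rangle=t'\langle Y,e\rangle,
\]
and neither inner product vanishes. The index is $i_0+1$ if $\lambda<0$, and $i_0$ otherwise. So
$\epsilon=(-1)^{i_0}\sign(\langle V,e\rangle\langle Y,e\rangle)$ at all nearby points, which proves the claim.

We have $t'>0$ at the start of the arc and $t'<0$ at its end. The two ends therefore have indices of different parity,
contrary to the hypothesis.
\end{proof}

\section{Proof of the main theorems}\label{sec:proof}

\subsection{Proof of Theorem~\ref{C}}

All model pairs are connected to each other by varying $\Lambda$. So there is a smooth path of admissible pairs from
$g_{\Lambda_k}$ to $g$. Lemma~\ref{lem:exist} and Proposition~\ref{prop:index} give the hypotheses of
Proposition~\ref{prop:degree}. \qed

\subsection{Proof of Theorem~\ref{B}}

The function $\xi=\zeta e^{-i\pi s/2}$ is $T$-invariant. Consider the metrics
\begin{equation}\label{eq:metrics}
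 |d\zeta-i\tau\zeta\,ds|^2+\Lambda^2(1+\kappa\Ree\xi)^2ds^2,
\end{equation}
where either $\kappa=0$ and $0\leq\tau\leq\frac\pi2$, or $\tau=\frac\pi2$ and $0<\kappa<\frac12$. They are invariant under
$T$ and $\iota$. Locally they are the Euclidean metric of a unit tube around a line, or around a circle of radius
$1/\kappa$. The Hessian of $|\zeta|^2-1$ has the eigenvalues $2$, $2$ and $2\kappa\Ree\xi/(1+\kappa\Ree\xi)>-2$, so this
function is $2$-convex. Hence all the metrics~\eqref{eq:metrics} are joined to the model.

For $\tau=\pi/2$, $\kappa=1/R$ and $\Lambda=2\pi R$, the map
\[
 (s,\zeta)\mapsto\bigl((R+\Ree\xi)e^{i(\pi-2\pi s)},\ \Imm\xi\bigr)\in\mathbb C\times\R
\]
is an isometry onto a solid torus of revolution. On $\Gamma$ we have $\xi=e^{i\theta}$ with
$e^{4i\theta}=e^{i(\pi-2\pi s)}$, so the image of $\Gamma$ is $\Gamma_R$. Apply Theorem~\ref{C} with $k=n-1$. \qed

\subsection{Proof of Theorem~\ref{A}}

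Now $(x,y,z)$ are the coordinates of $\R^3$, and $r$ is the half-turn about the $z$-axis. A subset of $\R^3$ is
\emph{symmetric} if it is invariant under the half-turns about all three axes. Planar domains, and functions on them, will be
even in $x$ and in $y$.

\paragraph{Step 1: pillows.} Let $\Omega$ be a smooth compact planar domain. Let $f$ be smooth on $\Omega$, with
$\Delta f>0$ and $f=0$ on $\partial\Omega$. For large $K$ the function $f+Kz^2$ is $2$-convex, and by the Hopf lemma zero is
a regular value. We call $\{f+Kz^2\leq0\}$ a \emph{pillow} over $\Omega$.

Suppose that $\Omega$ is an annulus surrounding the origin. Deform it, keeping its symmetries, to $\{|\varrho-3|\leq1\}$,
where $\varrho=|(x,y)|$. Along the deformation use the solution of $\Delta f=1$ and a large $K$. At the two ends
interpolate linearly, to the given $f$ and to $(\varrho-3)^2-1$, and finally lower $K$ to $1$. This connects the pillow to a
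round solid torus through symmetric pillows.

The half-turn $r$ acts freely on all of them. The quotient of the round torus is identified with $N$ by
\[
 (s,\zeta)\mapsto\bigl((3+\Ree\xi)e^{i\pi(1/2-s)},\ \Imm\xi\bigr).
\]
Its metric is~\eqref{eq:metrics} with $\kappa=\frac13$ and $\Lambda=3\pi$. The involution $\iota$ is induced by the
half-turn about the $x$-axis, and the fixed diameter at $s=\frac12$ lies on that axis.

By equivariant isotopy extension, the quotient of the original pillow is $N$ with a metric joined to the model. The curve
$\Gamma$ lifts to a symmetric link on the boundary of the pillow. It has two components, exchanged by $r$, and it contains
the four points where the $x$-axis meets that boundary. We call it, and every link symmetrically isotopic to it,
\emph{standard}.

Theorem~\ref{C} applies to each standard link. So for every odd $k$ the link bounds a symmetric embedded minimal surface in
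the pillow, with $\chi=-2k$. This surface is orientable: the link bounds an annulus on the boundary torus, and the union is
a closed embedded surface in $\R^3$. Its quotient by $r$ is connected and nonorientable. Hence it is connected, and $r$
reverses its orientation.

\paragraph{Step 2: the curve.} Let $\Omega$ be the closed disk of radius $4$ minus the open unit disks centred at
$(0,\pm2)$. Solve $\Delta f=1$ with zero boundary values, and let $N'=\{\psi\leq0\}$, $\psi=f+Kz^2$, be a pillow over
$\Omega$. Its boundary is a real-analytic surface of genus two. We call $\Omega\cap\{|x|\leq\frac12,\ |y|\leq2\}$ the
\emph{bar}. The $z$-axis meets $N'$ in a segment $I$, with endpoints $q_\pm$.

Fix a smooth convex function $p$ on $[0,\infty)$ that is positive on $[0,1)$, zero on $[1,\infty)$, and satisfies
$p(0)>-\min f$. Let $f_t=f+p(|x|/t)$ on the bar and $f_t=f$ elsewhere. For small $t>0$ the set $\{f_t\leq0\}$ is a smooth
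annulus, obtained by cutting the bar and rounding four corners. Indeed, near a corner $x$ and $-f$ are coordinates, and the
set is $\{-f\geq p(|x|/t)\}$. Between the corners its boundary is a graph over $y$. Since $p$ is convex,
$N_t=\{f_t+Kz^2\leq0\}$ is a pillow over this annulus, with the same $K$.

Fix a small $t_0$. Over each half of the bar, $\partial N_{t_0}$ is a disk whose centre lies on the $x$-axis, and a standard
link passes through both centres. After a symmetric isotopy, the link meets each of these disks exactly in its arc
$\{y=0\}$. Replace these two arcs by the two arcs of $\partial N'\cap\{y=0\}$ over the bar. The replaced arcs belong to
different components, so we obtain a smooth symmetric Jordan curve on $\partial N'$.

Truncate the Fourier series of a symmetric parametrization of this curve, and project the result to $\partial N'$. This
gives a symmetric real-analytic Jordan curve $\Gamma'\subset\partial N'$, as close to the smooth one as we wish. It is the
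curve of Theorem~\ref{A}, and it does not depend on $k$.

Over the bar, $\Gamma'$ consists of two arcs $(x,\pm y(x),\pm z(x))$ through $q_\pm$, with $y(x)$ odd and small and $z(x)$
even. They meet the $z$-axis orthogonally, and they lie on the symmetric surface
\[
 \Sigma=\{y=y(x)\,z/z(x)\},
\]
which also contains $I$. For $t\leq t_0$ let $\Gamma_t$ be $\Sigma\cap\partial N_t$ over the bar, and $\Gamma'$ elsewhere.
This link depends smoothly on $t$ and on the approximating curve, so it is standard.

Near $q_\pm$ the functions $x$ and $-\psi$ are coordinates on $\Sigma$. In them the part of $\Gamma_t$ with $x>0$ is the
convex graph $-\psi=p(x/t)$. Three facts follow.
\begin{itemize}[nosep]
\item As $t\to0$, the links $\Gamma_t$ converge smoothly away from $q_\pm$ to $\Gamma'$ together with two copies of $I$,
one from each side of the plane $x=0$.
\item On each side, the part of $\Gamma_t$ in a ball of small radius $\rho$ about $q_\pm$ has total curvature at most
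$\pi+O(\rho)$.
\item The lengths and total curvatures of the $\Gamma_t$ are bounded.
\end{itemize}

\paragraph{Step 3: the limit.} Fix an odd $k$, and let $M_t\subset N_t$ be the surface of Step~1 with boundary $\Gamma_t$.
We regard it as a subset of $N'$ cut open along the disk $\{x=0\}$ over the bar, so the two sides of the cut are treated
separately. The identity $\Delta|X|^2=4$ for the position vector bounds the areas, and the Gauss--Bonnet formula bounds
$\int|A|^2$.

At a point of $\Gamma'\setminus\{q_\pm\}$ the surfaces lie in a fixed wedge. To see this, use the barriers
$\psi\pm\delta h$, where $h$ is supported near the point, vanishes on $\Gamma'$, and has nonzero differential along
$\partial N'$ there. Over the half $x>0$ of the bar we have $|y|\leq Cx$ on $\Gamma_t$ and on $\{x=\frac12\}$. The
coordinates are harmonic, so
\begin{equation}\label{eq:wedge}
 |y|\leq Cx\qquad\text{on the part of $M_t$ over this half of the bar.}
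\end{equation}
This gives a wedge along $I$. At $q_\pm$, the inequalities~\eqref{eq:wedge} and $\psi\leq0$ confine the surfaces to a
convex cone that contains no line.

Thus Lemma~\ref{lem:cone} applies at every boundary point. As in Proposition~\ref{prop:compact}, a subsequence converges to
a symmetric embedded minimal surface $M_0$, smoothly and with multiplicity one away from the four corners. At each corner
the tangent cone of $M_0$ is a quarter-plane.

No topology is lost at a corner. By (Q1) and (Q2) applied to dilations, every small sphere about the corner meets $M_0$
transversally in one arc. After rescaling, this arc is $C^2$-close to a quarter circle. So $M_0$ is a topological sector
there. Fix such a sphere, of radius $\rho$. For small $t$, the part of $M_t$ inside it is bounded by one curve, made of an
arc of $\Gamma_t$, an almost quarter circle and two almost right angles. Its total curvature is at most
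\[
 \pi+\frac\pi2+\pi+o(1)<3\pi ,
\]
where $o(1)$ is small with $\rho$. Round the two angles within the surface and apply (Q3): this part is a disk.
Consequently $M_0$ is connected and orientable, $\chi(M_0)=-2k$, and $r$ reverses its orientation.

\paragraph{Step 4: closing the cut.} Let $M'$ be the image of $M_0$ in $\R^3$. By~\eqref{eq:wedge} it arises from $M_0$ by
identifying the two copies of $I$ and nothing else. The two sides are exchanged by the half-turn $r$ about $I$, so $M'$ is
smooth across the interior of $I$ by Schwarz reflection. Its boundary is $\Gamma'$. At $q_\pm$ its density is
$\frac14+\frac14$, so it is smooth there by (Q2). Hence $M'$ is an embedded minimal surface bounded by $\Gamma'$.

The two copies of $I$ are identified by the orientation-reversing map $r$, so $M'$ is orientable. Finally
$\chi(M')=-2k-1$, which means that $M'$ has genus $k+1$. As $k$ runs through the odd positive integers, we obtain every even
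genus $\gamma\geq2$. \qed

\section{Remarks and questions}

\paragraph{Symmetry.} Theorem~\ref{B} persists for all smooth curves that are $C^3$-close to $\Gamma_R$ and invariant under
the half-turn about the first coordinate axis. Such a curve is the image of $\Gamma_R$ under an equivariant isotopy close to
the identity, and the pulled-back metrics stay admissible. The half-turn itself is needed in our argument. Without it the
model solutions come in circles of translates, and a circle contributes zero to the degree.

\begin{question}
Does every smooth curve close to $\Gamma_R$ bound minimal surfaces of unbounded genus?
\end{question}

\paragraph{Convex position.} The solid torus is what makes the degree nonzero, and the method gives nothing for a curve on
the boundary of a convex body.

\begin{question}
Can a smooth Jordan curve on the boundary of a strictly convex body in $\R^3$ bound embedded minimal surfaces of unbounded
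genus?
\end{question}

\paragraph{Large genus.} We expect the surfaces of Theorem~\ref{B} to converge, as $n\to\infty$, to an immersed minimal
M\"obius strip, with a Scherk tower collapsing onto its double curve. This would agree with the picture
in~\cite{Kapouleas}, but we have not proved it.

\end{document}
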